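\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}

\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ga}{\gamma}
\newcommand{\ba}{\bar\alpha}
\newcommand{\bb}{\bar\beta}
\newcommand{\bg}{\bar\gamma}
\newcommand{\gd}{\delta}
\newcommand{\gl}{\lambda}
\newcommand{\gs}{\sigma}
\newcommand{\de}{\partial}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cC}{\mathcal C}
\newcommand{\cP}{\mathcal P}
\newcommand{\cE}{\mathcal E}
\newcommand{\HH}{\mathbb H^n}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}

\begin{document}
\title{Local Estimates for Fully Nonlinear Equations on CR Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove local second derivative estimates for the CR $k$-Yamabe equation,
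and for a general class of concave equations, on every strictly
pseudoconvex CR manifold of dimension at least five. They follow directly
from a one-sided $C^0$ bound, with no assumption of symmetry or on the
torsion. We deduce estimates of all orders and several existence theorems.
\end{abstract}
\vskip 1em

Let $(M,\theta)$ be a smooth strictly pseudoconvex pseudohermitian manifold
of dimension $2n+1$, $n\ge 2$, with Levi form $h$. We study fully nonlinear
equations on $M$ which are elliptic only along the contact distribution.
Using the Tanaka--Webster connection and a unitary frame, put
$$S_{\al\bb}(u)=\tfrac12(u_{\al\bb}+u_{\bb\al}),\qquad
\Delta u=\tr S(u),\qquad |\de u|^2=\sum_\ga|u_\ga|^2,$$
and write $u_0$ for the derivative along the Reeb field. The main example is
the CR $k$-Yamabe equation
\begin{equation}\label{e:yam}
\gs_k^{\frac1k}\big(S(u)-\tfrac12|\de u|^2h+P\big)=\psi(x)\,e^{-u},
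\end{equation}
where $P$ is the CR Schouten tensor of $\theta$. It prescribes the $k$th
elementary symmetric function of the Schouten tensor of $e^{-u}\theta$.

The Riemannian theory of this equation rests on the local estimates of Chang,
Gursky and Yang \cite{CGY} and Guan and Wang \cite{GW}. S.~Chen \cite{Chen}
found a proof that works for all concave operators. She applies the maximum
principle to a trace, $\Delta u+a|\nabla u|^2$, which dominates the gradient
because the solution is admissible. The third order terms cancel, and the
gradient square in the equation produces the good term
$\sum_iF^{ii}|\nabla^2u|^2$. The Hessian is thus bounded without a previous
gradient estimate.

In CR geometry, the case $k=1$ is the semilinear problem of Jerison and Lee
\cite{JL}; see \cite{Li} for recent work on its entire solutions. Li and
Monticelli \cite{LM} characterized the fully nonlinear CR invariant equations
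on the Heisenberg group, and comparison principles are proved in \cite{LM}
and \cite{LW}. Barbosa, Carneiro and Montenegro \cite{BCM} posed the CR
$k$-Yamabe problem. They proved ellipticity, studied solutions with vanishing
Cotton tensor, and proposed to follow the program of Sheng, Trudinger and
Wang \cite{STW}. That program depends on local estimates. To our knowledge,
no second derivative estimate for (\ref{e:yam}) has been published for any
$k\ge2$, even on the Heisenberg group. We prove these estimates here.

Chen's choice of a trace turns out to be particularly suited to the CR case.
The commutator of $S$ with a single horizontal second derivative has the same
weight, four, as the main term. The commutator of $S$ with $\Delta$ has
weight two. On the other hand, the cancellation of third order terms is no
longer complete. A term of size $|\de u||\de u_0|$ survives, multiplied by
the full trace of the linearized operator. In the directions where that
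operator is not too degenerate, we control it by putting $u_0^2$ into the
test function, a device from the gradient estimates of Cao and Yau \cite{CY}
and Baudoin and Garofalo \cite{BG}. In the other directions we use a new
observation: $\de u_0$ measures the failure of the Codazzi equation, and so
it is controlled by the concavity of the operator.

We treat a general class of equations. Let $b\neq0$ be a constant, let $B$ be
a smooth Hermitian tensor on $T^{1,0}M$, and set
$$W=W(u)=S(u)+b\,|\de u|^2h+B .$$
For a smooth positive function $f(x,z)$ we consider
\begin{equation}\label{e:main}
F(W)=f(x,u),
\end{equation}
where $F$ acts on the eigenvalues $\gl$ of $W$ with respect to $h$. Let
$\Gamma_k=\{\gl\in\mathbb R^n:\gs_1,\dots,\gs_k>0\}$, and let $\Gamma$ be an
open convex symmetric cone with $\Gamma_n\subset\Gamma\subsetneq\Gamma_1$. We
call $u$ \emph{admissible} if $\gl\in\Gamma$ at every point. The function
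$F\in C^\infty(\Gamma)$ is symmetric and homogeneous of degree one, with
$F(e)=1$ for $e=(1,\dots,1)$. We write $F^\al=\de F/\de\gl_\al$ and
$\cF=\sum_\al F^\al$, and we always assume:

(S0) $F>0$ in $\Gamma$, and $F$ extends continuously by zero to
$\de\Gamma$.\par
(S1) $F$ is concave.\par
(S2) $F^\al>0$ for all $\al$.\par
\noindent When $b>0$ we also need:\par
(U) $F^\al\ge\gd\cF$ for all $\al$ and some $\gd>0$.
\vskip 1em

By Darboux's theorem, $\ker\theta$ is locally the horizontal distribution of
the Heisenberg group $\HH$. We fix such a chart, or finitely many if $M$ is
closed. By $B_r$, $r\le1$, we mean a Carnot--Carath\'eodory ball of $\HH$
inside a chart. A constant \emph{depends on the geometry} if it depends on
the charts and on bounds in them for finitely many derivatives of $\theta$,
of a unitary frame and of its dual coframe. For a solution $u$ in $B_r$, let
$$c_{sup}(r)=\sup_{x\in B_r}\ \sum_{i+j\le2}
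|\nabla_x^i\de_z^jf|(x,u(x)),\qquad
c_{inf}(r)=\inf_{x\in B_r}f(x,u(x)).$$

\begin{theorem}\label{t:local}(Local estimates)
Let $u\in C^4(B_r)$ be an admissible solution of (\ref{e:main}). Assume one
of the following.\par
\underline{case (a)}: $b<0$.\par
\underline{case (b)}: $b>0$ and $F$ satisfies (U).\par
\noindent Then
$$\sup_{B_{r/2}}\big(|\de u|^2+|u_0|+|\Delta u|\big)
\le C_1\big(r^{-2}+c_{sup}(r)\big).$$
Here $C_1$ depends only on $n$, $b$, $\|B\|_{C^2}$, the geometry, and in case
(b) on $\gd$. In particular it does not involve $c_{inf}(r)$. The same bound
holds for $|u_{\al\bb}|$, with a constant depending also on $\Gamma$.
\end{theorem}

Equation (\ref{e:yam}) belongs to case (a). An example of case (b) is the
equation for negative Webster Ricci curvature. The remaining derivatives are
bounded as soon as $f$ is bounded below.

\begin{theorem}\label{t:smooth}(Higher order estimates)
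In the situation of Theorem~\ref{t:local}, $u$ is smooth, and for each
$m\ge2$,
$$\|u\|_{C^{m,\be}(B_{r/2})}\le C_2 .$$
The constants $\be>0$ and $C_2$ depend only on $m,r,n,b,F,B$, the geometry,
a positive lower bound for $c_{inf}(r)$, a bound for $\sup|u|$, and the $C^m$
norm of $f$ on $B_r\times[\inf u,\sup u]$.
\end{theorem}

\begin{theorem}\label{t:exist}(Existence)
Let $M$ be closed and connected. Assume case (a) or (b), and that some smooth
function is admissible. For a smooth $\psi>0$ and constants $\mu>0$ and $s$,
consider smooth admissible solutions of
\begin{equation}\label{e:s}
F(W)=\mu\,\psi(x)\,e^{-su}.
\end{equation}
\begin{description}
\item{(i)} If $s<0$, there is exactly one solution.
\item{(ii)} If $s=0$, there is a solution for exactly one value $\mu=\mu_1$.
It is unique up to an additive constant.
\item{(iii)} If $b=-\frac12$ and $0<s<\frac12$, there is a solution.
\item{(iv)} If $b=-\frac12$, $0<s\le1$ and $\mu_1<\epsilon_0$, there is a
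solution. Here $\epsilon_0>0$ depends only on $n$, $\|B\|_{C^2}$,
$\|\psi\|_{C^2}$ and the geometry.
\end{description}
\end{theorem}

Equation (\ref{e:yam}) has $s=1$. We solve it only under the smallness
condition in (iv), and we do not claim existence on every $k$-positive CR
manifold. What we show in general is that blow-up of the conformal factor is
the only way its solutions can lose compactness.

Section~\ref{s:back} collects algebraic facts, commutation formulas and the
linear theory. Section~\ref{s:app} contains the geometric consequences. The
three theorems are proved in Sections~\ref{s:local}, \ref{s:smooth} and
\ref{s:exist}.

\section{Background}\label{s:back}

We begin with the properties of $F$ that will be used.

\begin{lemma}\label{l:sym}
Let $\gl\in\Gamma$.
\begin{description}
\item{(a)} $\sum_\al F^\al\gl_\al=F$, $\ \cF\ge1$, and $nF\le\gs_1$.
\item{(b)} $|\gl|\le C(\Gamma)\,\gs_1(\gl)$.
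\item{(c)} Put $k_{\al\be}=(F^\be-F^\al)/(\gl_\al-\gl_\be)$ if
$\gl_\al\ne\gl_\be$, and $k_{\al\be}=0$ otherwise. Then $k_{\al\be}\ge0$,
and at the diagonal matrix with entries $\gl$ every Hermitian $U$ satisfies
$$-D^2F(U,U)\ge\sum_{\al\neq\be}k_{\al\be}|U_{\al\bb}|^2 .$$
\end{description}
\end{lemma}
\begin{proof}
(a) The first formula is Euler's. The other two say that $F(e)$ lies below
the tangent plane at $\gl$, and that $F(\gl)$ lies below the tangent plane
at $e$.

(b) If this fails, $\overline\Gamma$ contains some $\gl\ne0$ with
$\gs_1(\gl)=0$. The permutations of $\gl$ sum to zero and span the hyperplane
$\{\gs_1=0\}$. So the convex cone $\overline\Gamma$ contains this hyperplane,
and $\Gamma=\Gamma_1$, which is excluded.

(c) By the formula for the second derivative of a function of eigenvalues
(see \cite{An}; the Hermitian case is identical),
$$D^2F(U,U)=\sum_{\al,\be}\frac{\de^2F}{\de\gl_\al\de\gl_\be}
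U_{\al\ba}U_{\be\bb}
+\sum_{\al\ne\be}\frac{F^\al-F^\be}{\gl_\al-\gl_\be}|U_{\al\bb}|^2,$$
with a limit when two eigenvalues agree. Concavity and symmetry make the
first sum, and every term of the second, nonpositive.
\end{proof}

For $0\le l<k\le n$ and $k\ge2$, a multiple of $(\gs_k/\gs_l)^{1/(k-l)}$
satisfies (S0)--(S2) in $\Gamma_k$; see \cite[Lemma 2]{Chen}.

Next come the commutation formulas. Indices are written in the order of
differentiation, so that $u_{\al\bb}=S_{\al\bb}+\frac i2\gd_{\al\be}u_0$.
Define $N\geq0$ by
$$N^2=\sum_{\al,\ga}\big(|u_{\ga\al}|^2+|u_{\ga\ba}|^2\big).$$
Note that $|S(u)|+|u_0|\le CN$.

\begin{lemma}\label{l:comm}
For a real function $u\in C^4$ and $S=S(u)$,
\begin{align}
S_{\al\bb,\ga}-S_{\ga\bb,\al}
&=\tfrac i2(\gd_{\al\be}u_{0\ga}-\gd_{\ga\be}u_{0\al})+O(|\de u|),
\label{c:1}\\
\tfrac12(u_{\ga\al\bb}+u_{\ga\bb\al})
&=S_{\al\bb,\ga}+i\gd_{\ga\be}u_{0\al}+O(|\de u|),\label{c:2}\\
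u_{\ga0}=u_{0\ga}+O(|\de u|),\qquad
S_{\al\bb,0}&=S_{\al\bb}(u_0)+O(N+|\de u|),\label{c:3}\\
(\Delta S)_{\al\bb}&=S_{\al\bb}(\Delta u)+O(N+|\de u|).\label{c:4}
\end{align}
The implied constants depend on the geometry.
\end{lemma}
\begin{proof}
Give weight one to $\nabla_\al,\nabla_{\ba}$ and weight two to $\nabla_0$.
By the Ricci identities \cite[Section 2]{Lee}, on horizontal tensors each of
$$\nabla_{\bb}\nabla_\al-\nabla_\al\nabla_{\bb}-i\gd_{\al\be}\nabla_0,\qquad
\nabla_\be\nabla_\al-\nabla_\al\nabla_\be$$
is of order zero. The commutator of $\nabla_0$ and $\nabla_\al$ is the
torsion times a horizontal derivative, plus a term of order zero. On
functions the terms of order zero are absent. Hence an identity of weight $j$
that holds on $\HH$ holds on $M$ up to derivatives of $u$ of weight between
$1$ and $j-2$.

It remains to compute on $\HH$. There $\nabla_0$ commutes with everything,
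which gives (\ref{c:3}), and
$S_{\al\bb}=\nabla_\al\nabla_{\bb}+\frac i2\gd_{\al\be}\nabla_0$. This
expression gives (\ref{c:1}), and also
$[S_{\al\bb},\nabla_\ga]=i\gd_{\ga\be}\nabla_\al\nabla_0$, which is
(\ref{c:2}). Taking the trace and then the conjugate, we get
$[\Delta,\nabla_\al]=i\nabla_\al\nabla_0$ and
$[\Delta,\nabla_{\bb}]=-i\nabla_{\bb}\nabla_0$. These two terms cancel in
$[\Delta,\nabla_\al\nabla_{\bb}]$, and (\ref{c:4}) follows.
\end{proof}

Finally we recall the linear theory. Let $(z,t)\in\mathbb R^{2n}\times
\mathbb R$ be exponential coordinates on $\HH$. Let $X_1,\dots,X_{2n}$ be the
left invariant horizontal fields, $d$ the Carnot--Carath\'eodory distance,
and $D^2v$ the matrix $\frac12(X_iX_j+X_jX_i)v$. The space $C_b^{j,\nu}$,
$0<\nu<1$, consists of the functions whose derivatives along the $X_i$, up to
order $j$, are $\nu$-H\"older for $d$. Let $B'\Subset B''$ be balls.

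(L1) (\cite{FS1}, \cite[Section 5]{JL}) We have
$\|v\|_{C_b^{1,\nu}(B')}\le C\sup_{B''}(|\Delta v|+|v|)$. If $M$ is closed,
$\Delta-1$ is an isomorphism from $C_b^{2,\nu}(M)$ onto $C_b^{0,\nu}(M)$.

(L2) (\cite{Xu}, \cite{BB}) Let $L=\sum a_{ij}X_iX_j+\sum b_iX_i+c$ have
coefficients in $C_b^{0,\nu}$, with $(a_{ij})$ symmetric and uniformly
positive. Then $v\in C^{2,\nu}_b(B'')$ satisfies
$\|v\|_{C_b^{2,\nu}(B')}\le C(\|Lv\|_{C_b^{0,\nu}(B'')}+\sup_{B''}|v|)$.

\section{Applications}\label{s:app}

We apply the theorems to two curvature equations.
\vskip 1em
1. \emph{The CR $k$-Yamabe equation}
\vskip 1em

In terms of the Webster Ricci and scalar curvatures, the CR Schouten tensor
is $P=\frac1{n+2}\big(Ric-\frac R{2(n+1)}h\big)$. For
$\hat\theta=e^{-u}\theta$ one has $\hat h=e^{-u}h$ and (see \cite{BCM})
\begin{equation}\label{e:law}
\hat P=S(u)-\tfrac12|\de u|^2h+P .
\end{equation}
Let $0\le l<k\le n$, $k\ge2$, and let $\psi>0$ be smooth. Consider
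\begin{equation}\label{e:quot}
\Big(\frac{\gs_k}{\gs_l}\Big)^{\frac1{k-l}}(\hat h^{-1}\hat P)=\psi,
\qquad \hat P\in\Gamma_k .
\end{equation}
For $l=0$ this is (\ref{e:yam}). The next result is the CR counterpart of the
estimates in \cite{GW} and \cite{Chen}.

\begin{corollary}
A $C^4$ solution of (\ref{e:quot}) in $B_r$ satisfies
$$\sup_{B_{r/2}}\big(|\de u|^2+|u_{\al\bb}|\big)
\le C\big(r^{-2}+\sup_{B_r}e^{-u}\big),$$
where $C$ depends only on $n,k,l,\|\psi\|_{C^2}$ and the geometry. If $M$ is
closed and connected, then for each $K$ the set of solutions on $M$ with
$u\ge-K$ is compact in $C^\infty(M)$.
\end{corollary}
\begin{proof}
By (\ref{e:law}) we are in case (a), with $b=-\frac12$, $B=P$, and $f$ a
multiple of $\psi e^{-u}$. Theorem~\ref{t:local} gives the estimate. For the
second statement fix one solution $u_*$. At a minimum point of $u-u_*$ we
have $W(u)\ge W(u_*)$, hence $u\le u_*$ there. Together with the gradient
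estimate this bounds $u$ from above, and Theorem~\ref{t:smooth} applies.
Limits are admissible by (S0).
\end{proof}

\begin{corollary}
Let $M$ be closed and connected, with $P\in\Gamma_k$ and $k\geq2$. There is
$\epsilon>0$, depending only on $n$, $k$ and the geometry, with the following
property. If $\max\gs_k(P)<\epsilon$, then some $\hat\theta=e^{-u}\theta$ has
$\hat P\in\Gamma_k$ and $\gs_k(\hat h^{-1}\hat P)=1$.
\end{corollary}
\begin{proof}
Take $\psi=1$ in Theorem~\ref{t:exist}. At a maximum point of the solution in
(ii) we have $W\le P$, so $\mu_1\le\max F(P)$. Now use (iv) with $s=1$.
\end{proof}

\vskip 1em
2. \emph{Negative Webster Ricci curvature}
\vskip 1em

For $t>0$ put $P^t=P+t(\tr P)h$. When $t=\frac1{n+2}$, this is $Ric/(n+2)$.
The following is the CR version of a theorem of Gursky and Viaclovsky
\cite{GV}. Its hypothesis is clearly necessary.

\begin{corollary}
Let $M$ be closed and connected, $t>0$ and $2\le k\le n$. Suppose that
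$-P^t\in\Gamma_k$ for some positive multiple of $\theta$. Then for every
smooth $\psi>0$ there is a unique $\hat\theta=e^u\theta$ with
$$-\hat P^t\in\Gamma_k,\qquad \gs_k^{\frac1k}(-\hat h^{-1}\hat P^t)=\psi .$$
In particular, if $Ric<0$, there is a unique such contact form with
$\widehat{Ric}<0$ and $\det(-\hat h^{-1}\widehat{Ric})=1$.
\end{corollary}
\begin{proof}
By (\ref{e:law}), $-\hat P=W$ with $b=\frac12$ and $B=-P$. Let $F$ be the
normalized multiple of $\gs_k^{1/k}(\gl+t\gs_1(\gl)e)$ on the cone
$\{\gl:\gl+t\gs_1(\gl)e\in\Gamma_k\}$. This cone is smaller than $\Gamma_1$
because $k\ge2$. Conditions (S0)--(S2) hold, and the chain rule gives (U)
with $\gd=t/(1+nt)$. Apply Theorem~\ref{t:exist}(i) with $s=-1$.
\end{proof}

\section{Proof of Theorem~\ref{t:local}}\label{s:local}

\begin{proof}
Put $q=|\de u|^2$ and $\kappa=1+c_{sup}(r)$. At the point under
consideration we choose the frame so that $W$ is diagonal. The letter $C$
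denotes constants with the dependence allowed for $C_1$. They never depend on
the parameters $a$ and $K$ introduced below. We use the linearized operator
$$\cL v=\sum_\al F^\al S_{\al\ba}(v)+2b\,\cF\re\sum_\ga u_{\bg}v_\ga$$
and the weighted norm
$$N_F^2=\sum_{\al,\ga}F^\al\big(|u_{\ga\al}|^2+|u_{\ga\ba}|^2\big)
\le\cF N^2 .$$
By Lemma~\ref{l:sym}(a), $\sum F^\al S_{\al\ba}=-b\cF q+O(\kappa\cF)$. Since
$N_F^2\ge\sum F^\al S_{\al\ba}^2$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{i:q}
N_F^2\ge\cF\big(\tfrac12b^2q^2-C\kappa^2\big),\qquad\text{hence}\qquad
q\le C(N+\kappa).
\end{equation}

\emph{Step 1: differentiating the equation.}
By the product rule and (\ref{c:2}),
\begin{equation}\label{e:Sq}
S_{\al\ba}(q)=\sum_\ga\big(|u_{\ga\al}|^2+|u_{\ga\ba}|^2\big)
+2\re\sum_\ga u_{\bg}S_{\al\ba,\ga}+2\re(iu_{0\al}u_{\ba})+O(q).
\end{equation}
Differentiate (\ref{e:main}) once horizontally and use (\ref{e:Sq}). Then
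differentiate it along the Reeb field and use (\ref{c:3}). We obtain
\begin{align}
\cL q&=N_F^2+2\re\sum_\al iF^\al u_{0\al}u_{\ba}+O(\kappa\cF(1+q)),
\label{e:Lq}\\
\cL u_0&=O(\kappa\cF(1+N+q)).\label{e:Lu0}
\end{align}
Applying $\Delta$ to (\ref{e:main}) gives
$\sum F^\al(\Delta W)_{\al\ba}=\cC+O(\kappa(1+N+q))$, where
$$\cC=-\sum_\ga D^2F(W_{,\ga},W_{,\bg}).$$
We compute $\Delta W$ from (\ref{c:4}) and the trace of (\ref{e:Sq}). The
term of $b\Delta q$ that contains $(\Delta u)_\ga$ is exactly the first order
part of $\cL\Delta u$. Therefore
\begin{equation}\label{e:LD}
\cL\Delta u=\cC-b\cF N^2-2b\cF\re\sum_\al iu_{0\al}u_{\ba}
+O(\kappa\cF(1+N+q)).
\end{equation}
Write $W_{,\ga}=U+iV$ with $U,V$ Hermitian. Then $W_{,\bg}=U-iV$, and
$$|W_{\al\bb,\ga}|^2+|W_{\be\ba,\ga}|^2=2|U_{\al\bb}|^2+2|V_{\al\bb}|^2 .$$
So Lemma~\ref{l:sym}(c) yields
$\cC\ge\sum_{\al\ne\be}\sum_\ga k_{\al\be}|W_{\al\bb,\ga}|^2$. Since
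$(F^\be-F^\al)^2\le2k_{\al\be}\cF|W|$, it follows that for each $\al$,
\begin{equation}\label{i:conc}
\sum_\be|F^\be-F^\al|\,|W_{\al\bb,\be}|\le C(\cC\cF|W|)^{\frac12}.
\end{equation}

\emph{Step 2: the test function.}
Let $a\ge2n(1+|b|)$ be a large constant, and put
$$L=\Delta u+aq+1+\sup|\tr B| .$$
Admissibility gives $L>\tr W+\frac a2q>0$. Let $\Phi$ be the positive root of
\begin{equation}\label{e:Phi}
\Phi=L+\frac{a^4u_0^2}{\Phi}.
\end{equation}
Then $\Phi\in C^2$, $\Phi\ge L$ and $\Phi\ge a^2|u_0|$. By (\ref{i:q}),
$$\Phi\le L+a^2|u_0|\le Ca^2(N+\kappa).$$
Choose a cutoff $0\le\eta\le1$, compactly supported in $B_r$ and equal to one
on $B_{r/2}$, with $|\de\eta|^2\le C\eta r^{-2}$ and $|S(\eta)|\le Cr^{-2}$.
We claim that, for suitable $a$ and $K$,
\begin{equation}\label{i:goal}
\eta\Phi\le K(r^{-2}+\kappa).
\end{equation}
This bounds $\tr W$, $q$ and $|u_0|$ on $B_{r/2}$. The theorem follows, the
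last statement by Lemma~\ref{l:sym}(b).

Suppose that (\ref{i:goal}) fails at a maximum point $x_0$ of $\eta\Phi$. All
further computations take place at $x_0$. We write $o(X)$ for a term bounded
by $\epsilon X$, where $\epsilon\to0$ as $K\to\infty$ with $a$ fixed. Both
$\kappa$ and $(\eta r^2)^{-1}$ are at most $\Phi/K$. For large $K$ this
forces $N\ge\kappa$, and so
\begin{equation}\label{i:size}
\Phi\le Ca^2N,\quad q+|W|\le CN,\quad |q_\al|\le CN\sqrt q,\quad
\kappa+\frac1{\eta r^2}=o(N).
\end{equation}
In particular, the error terms in (\ref{e:Lq})--(\ref{e:LD}) are
$o(\cF N^2)$.

At the maximum point, $\Phi_\al=-\Phi\eta_\al/\eta$ and
$\cL(\eta\Phi)\le0$. Hence
$$\Phi_\al=o(N^{\frac32}),\quad \frac{|\Phi_\al|^2}{\Phi}=o(N^2),\quad
\cL\Phi\le C\cF\Phi\Big(\frac1{\eta r^2}+\sqrt{\frac q{\eta r^2}}\Big)
=o(\cF N^2).$$
Let $\omega=1+a^4u_0^2/\Phi^2\in[1,2]$. Differentiating (\ref{e:Phi}), we
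find
\begin{align*}
\omega\,\Phi_\al&=L_\al+\frac{2a^4u_0}\Phi\,u_{0\al},\\
\omega\,\cL\Phi&=\cL L+\frac{2a^4u_0}\Phi\,\cL u_0
+\frac{2a^4}\Phi\sum_\al F^\al\Big|u_{0\al}-\frac{u_0\Phi_\al}\Phi\Big|^2 .
\end{align*}
Recall that $a^2|u_0|\le\Phi$. The first line gives
\begin{equation}\label{i:La}
|L_\al|\le2a^2|u_{0\al}|+o(N^{\frac32}).
\end{equation}
The second, with (\ref{e:Lu0}) and $2|x-y|^2\ge|x|^2-2|y|^2$, gives
$$\cL L+Z\le o(\cF N^2),\qquad\text{where}\quad
Z=\frac{a^4}\Phi\sum_\al F^\al|u_{0\al}|^2 .$$
Introduce the quantity
$$Y=a\sum_\al(\cF F^\al)^{\frac12}|u_{0\al}||u_\al| .$$
By Cauchy--Schwarz and (\ref{i:size}),
\begin{equation}\label{i:Y}
Y\le\big(Z\cF q\,\Phi/a^2\big)^{\frac12}\le C(Z\cF Nq)^{\frac12}.
\end{equation}
Now insert (\ref{e:Lq}) and (\ref{e:LD}) into $\cL L$. As
$F^\al\le(\cF F^\al)^{1/2}$, we arrive at
\begin{equation}\label{i:main}
\cC+Z-b\cF N^2+aN_F^2\le 2|b|\,\cF\sum_\al|u_{0\al}||u_\al|+2Y+o(\cF N^2).
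\end{equation}

\emph{Step 3: the Reeb term.}
We show that for each $\al$,
\begin{equation}\label{i:reeb}
\cF|u_{0\al}||u_\al|\le
C\big(Y+(\cC\cF Nq)^{\frac12}+\cF Nq\big)+o(\cF N^2).
\end{equation}
If $a^2F^\al\ge\cF$, then $\cF\le a(\cF F^\al)^{1/2}$, and the left side is
at most $Y$.

Suppose instead that $a^2F^\al<\cF$. By (\ref{c:1}), for every $\be\ne\al$,
$$W_{\be\bb,\al}-W_{\al\bb,\be}=\tfrac i2u_{0\al}+bq_\al+O(1+\sqrt q).$$
Multiply by $F^\be-F^\al$ and sum over $\be$. The equation gives
$\sum_\be F^\be W_{\be\bb,\al}=O(\kappa(1+\sqrt q))$. Hence
\begin{multline}\label{e:cod}
(\cF-nF^\al)\big(\tfrac i2u_{0\al}+bq_\al\big)
=-\sum_\be(F^\be-F^\al)W_{\al\bb,\be}\\
-F^\al(\tr W)_\al+O(\kappa\cF(1+\sqrt q)).
\end{multline}
On the left, $\cF-nF^\al\ge\cF/2$. The sum on the right is at most
$C(\cC\cF N)^{1/2}$ by (\ref{i:conc}). For the next term we use
$(\tr W)_\al=L_\al-(a-nb)q_\al+O(1)$, together with (\ref{i:La}) and
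$a^2F^\al\le\min\{\cF,\,a(\cF F^\al)^{1/2}\}$. This gives
$$F^\al|(\tr W)_\al|\le2a(\cF F^\al)^{\frac12}|u_{0\al}|
+C\cF N\sqrt q+o(\cF N^{\frac32}).$$
Multiplying (\ref{e:cod}) by $|u_\al|\le\sqrt q$ and using (\ref{i:size}), we
obtain (\ref{i:reeb}).

\emph{Step 4: conclusion.}
Substitute (\ref{i:Y}) and (\ref{i:reeb}) into (\ref{i:main}). The square
roots are absorbed by $\cC+Z$, and what remains is
$$-b\cF N^2+aN_F^2\le C\cF Nq+o(\cF N^2),$$
with $C$ independent of $a$.

case (a): By (\ref{i:q}),
$$|b|N^2+\tfrac a2b^2q^2-CNq\le o(N^2).$$
Fix $a$ so large that the left side is at least $\frac{|b|}2N^2$. For large
$K$ this is a contradiction.

case (b): By (U), $N_F^2\ge\gd\cF N^2$. Since $q\le CN$, we get
$(a\gd-b-C)N^2\le o(N^2)$. Again we fix $a$ large and then take $K$ large.

This proves (\ref{i:goal}).
\end{proof}

\section{Proof of Theorem~\ref{t:smooth}}\label{s:smooth}

After Theorem~\ref{t:local}, the equation is uniformly elliptic in the
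horizontal directions. In the Riemannian case one would now quote the
Evans--Krylov theorem. Its usual proof needs the Krylov--Safonov inequality,
which we cannot quote for horizontal operators (see \cite{Go}). We therefore
prove the auxiliary estimate that we need. The argument combines Simon's
blow-up method \cite{Si} with translations along the center, in the spirit of
Margulis's work on harmonic functions on nilpotent groups \cite{Ma}.

Let $\cE$ be the class of concave functions $H$ on symmetric $2n\times2n$
matrices with
$$\Lambda^{-1}\tr A'\le H(A+A')-H(A)\le\Lambda\tr A'\qquad
\text{for }A'\ge0 .$$

\begin{proposition}\label{p:ek}
There is $\nu=\nu(n,\Lambda)\in(0,1)$ with the following property. Let
$G(x,\cdot)\in\cE$ for each $x$, and let
$|G(x,A)-G(y,A)|\le Kd(x,y)^\nu(1+|A|)$. If $u$ is of class $C_b^{2,\nu}$
near $\overline{B_1}\subset\HH$ and $G(x,D^2u)=0$, then
$$\|u\|_{C_b^{2,\nu}(B_{1/2})}\le C(n,\Lambda,K)\big(1+\sup_{B_1}|u|\big).$$
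\end{proposition}

Let $\cP$ be the space of polynomials $p(z)+ct$ with $\deg p\le2$. It is
invariant under left translations and dilations. We have $D^2t=0$, so $D^2$
is constant on each element of $\cP$. Put
$$E(v;x,r)=\min_{p\in\cP}\ \sup_{B_r(x)}|v-p| .$$
If $v\in C_b^{2,\nu}$, then $E(v;x,r)=O(r^{2+\nu})$ by Taylor's inequality
\cite[Theorem 1.42]{FS2}. Conversely, let $0\le\nu<1$, and suppose that
$E(v;y,\rho)\le k\rho^{2+\nu}$ for $y\in B_r(x)$ and $\rho\le r$. Comparing
the best polynomials on consecutive dyadic balls and summing, as in
Campanato's theorem, gives the following standard bounds.

(E1) If $r=1$, then $v$ is Lipschitz on $B_{1/2}(x)$ with constant
$C(n)(k+\sup_{B_1(x)}|v|)$.

(E2) If $r\ge1$, then
$\sup_{B_r(x)}|v|\le C(n)r^{2+\nu}\log(2r)(k+\sup_{B_1(x)}|v|)$.

(E3) If $\nu>0$ and $v\in C_b^{2,\nu}$, then on $B_{r/2}(x)$,
$$\sup|X_iX_jv|+r^\nu[X_iX_jv]_\nu
\le C(n,\nu)\big(kr^\nu+r^{-2}\sup_{B_r(x)}|v|\big).$$

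Let $\mathcal M^-$ be Pucci's minimal operator with constants $\Lambda^{-1}$
and $\Lambda$. A \emph{supersolution} is a continuous function $w$ with
$\mathcal M^-(D^2w)\le0$ in the viscosity sense.

\begin{lemma}\label{l:spread}
If $w\ge0$ is a supersolution on $\HH$ and $w\ge1$ on $B_\rho(y)$, then
$w\ge c(n,\Lambda,R/\rho)>0$ on $B_R(y)$.
\end{lemma}
\begin{proof}
We may take $y=0$ and $R=1$. Every point of $B_1$ is reached from $0$ along a
bounded number of integral segments of the fields $\pm X_i$, each of length
at most some $\ell=\ell(n)$ \cite[Lemma 1.40]{FS2}. By left invariance and
iteration, it suffices to bound $w$ below on a fixed neighborhood of one such
segment issuing from $0$.

Take coordinates $(\xi_0,\xi')$ centered at $0$ in which the field is
$\de/\de\xi_0$. Choose $\epsilon$ so that the disc
$\{\xi_0=0,\ |\xi'|\le\epsilon\}$ lies in $B_\rho$, and set
$$\zeta=1-\frac{|\xi'|^2}{\epsilon^2}-\frac{\xi_0}{2\ell}.$$
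On the bounded region $\{\xi_0>0,\ \zeta>0\}$ we have, for large $m$,
$$\mathcal M^-(D^2e^{m\zeta})\ge
e^{m\zeta}\Big(\frac{m^2}{4\Lambda\ell^2}-Cm\Big)>0 .$$
Hence $w\ge(e^{m\zeta}-1)/(e^m-1)$ there. Since $\zeta\ge\frac12$ on the
segment, the claim follows.
\end{proof}

A bounded horizontal drift only changes the term $Cm$. So the same barrier,
used along thin tubes, gives Bony's strong maximum principle \cite{Bo} for
the operators $\sum a_{ij}X_iX_j+\sum b_iX_i$ with bounded coefficients and
$(a_{ij})$ uniformly positive.

\begin{lemma}\label{l:liou}
There is $\nu=\nu(n,\Lambda)\in(0,1)$ with the following property. Suppose
that $H\in\cE$, that $v\in C_{b,loc}^{2,\nu}(\HH)$ solves $H(D^2v)=0$, and
that $E(v;x,r)\le r^{2+\nu}$ for all $x$ and $r$. Then $v\in\cP$.
\end{lemma}
\begin{proof}
Otherwise there are counterexamples $v_j$, $H_j$ with $\nu_j\to0$. After a
translation, a dilation, multiplication by a constant and subtraction of a
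polynomial, we may assume that
$$E(v_j;x,r)\le r^{2+\nu_j},\qquad E(v_j;0,1)\ge\tfrac12,\qquad
\sup_{B_1}|v_j|\le1 .$$Touching $v_j$ from above and from below in $B_1$ by fixed smooth functions
shows that $H_j(0)$ is bounded. By (E1) and (E2), along a subsequence
$v_j\to v$ and $H_j\to H\in\cE$ locally uniformly. The limit is a viscosity
solution of $H(D^2v)=0$, with $E(v;x,r)\le r^2$ and $E(v;0,1)\ge\frac12$. We
obtain a contradiction by showing that $v\in\cP$.

For $\tau\ne0$ put $w_\tau(z,t)=(v(z,t+\tau)-v(z,t))/\tau$. Translation in
$t$ preserves the equations, and the $H_j$ are concave. Therefore $w_\tau$,
$-w_\tau$ and, for $\tau>0$, $w_{-\tau}-w_\tau$ are supersolutions. Indeed,
the corresponding functions built from $v_j$ are classical supersolutions,
and this property passes to the limit. Subtracting an element of $\cP$ from
$v$ changes all the $w_\tau$ by the same constant. So (E1) and scaling give
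\begin{equation}\label{i:w}
|w_\tau-w_{-\tau}|\le C,\qquad
|w_\tau(x)-w_\tau(y)|\le C|\tau|^{-\frac12}d(x,y).
\end{equation}

First we show that $v$ is concave in $t$. Fix $\tau>0$ and suppose that
$g=w_\tau-w_{-\tau}$ has supremum $m>0$. Then $m-g$ is a Lipschitz
supersolution with infimum zero. By Lemma~\ref{l:spread}, for each $R$ we
have $g\ge m/2$ on $B_R(x)$ whenever $g(x)$ is close enough to $m$. So for
every integer $J\ge1$ there is a point $(z,t)$ at which
$$w_{J\tau}-w_{-J\tau}=\frac1J\sum_{|i|<J}(J-|i|)\,g(z,t+i\tau)
\ge\frac{Jm}2 .$$
This contradicts (\ref{i:w}). Hence $g\le0$ for all $\tau>0$.

Next we show that $v$ is affine in $t$. By concavity and (\ref{i:w}), the
limits $c_\pm=\lim_{\tau\to\pm\infty}w_\tau$ are finite and independent of
the point, and $c_+\le w_\tau\le c_-$. Suppose that $c_+<c_-$. By
(\ref{i:w}), there is $\rho>0$ such that, for all large $\tau$, the
nonnegative supersolution $c_--w_\tau$ is at least $\frac12(c_--c_+)$ on
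$B_{\rho\sqrt\tau}(0)$. The point $(0,-\tau)$ has distance $C\sqrt\tau$ from
the origin. So Lemma~\ref{l:spread} bounds $c_--w_\tau(0,-\tau)$ below by a
positive constant independent of $\tau$. But
$w_\tau(0,-\tau)=w_{-\tau}(0,0)\to c_-$. Thus $c_+=c_-$.

We now have $v=c_+t+v_0(z)$, where $v_0$ is a viscosity solution of the
Euclidean equation $H(D^2v_0)=0$ on $\mathbb R^{2n}$. The Euclidean
Evans--Krylov theorem \cite[Theorem 6.6]{CC} gives $\bar\nu>0$ with
$$[D^2v_0]_{\bar\nu,\{|z|<r/2\}}\le
Cr^{-2-\bar\nu}\big(\sup_{|z|<r}|v_0|+r^2|H(0)|\big).$$
By (E2), the right side tends to zero as $r\to\infty$. Hence $v\in\cP$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:ek}]
Take $\nu$ from Lemma~\ref{l:liou}. Let $d_x=1-d(0,x)$ and
$$Q=\sup\big\{(d_x/r)^{2+\nu}E(u;x,r):\ x\in B_1,\ r\le d_x/2\big\}<\infty.$$
By (E1) and (E3) it suffices to prove $Q\le C(1+\sup|u|)$. If this fails, we
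divide by $Q$ and obtain $u_j$, $G_j$ with $Q_j=1$, $\sup|u_j|\to0$, and
$$|G_j(x,A)-G_j(y,A)|\le Kd(x,y)^\nu(\epsilon_j+|A|),\qquad\epsilon_j\to0.$$
Apply (E3) with $r=\epsilon d_x$, and let $j\to\infty$ and then
$\epsilon\to0$. This shows that $d_x^2|D^2u_j(x)|\to0$ uniformly in $x$.

Choose $x_j$ and $r_j$ with $(d_j/r_j)^{2+\nu}E(u_j;x_j,r_j)\ge\frac12$,
where $d_j=d_{x_j}$. Since $\sup|u_j|\to0$, we have $r_j/d_j\to0$. Let $p_j$
be a best polynomial on $B_{r_j}(x_j)$, and let $m_j=r_j^\nu d_j^{-2-\nu}$.
For $y=(z,t)$ write $y_j=x_j\cdot(r_jz,r_j^2t)$, and define
$$v_j(y)=(d_j/r_j)^{2+\nu}(u_j-p_j)(y_j),\qquad
H_j(A)=m_j^{-1}G_j(x_j,D^2p_j+m_jA).$$
Then $H_j\in\cE$, $|v_j|\le1$ on $B_1$, and $E(v_j;0,1)\ge\frac12$. Locally
uniformly, $E(v_j;y,\rho)\le(1+o(1))\rho^{2+\nu}$ and
$$|H_j(D^2v_j(y))|\le
Kd(0,y)^\nu d_j^{2+\nu}\big(\epsilon_j+|D^2u_j(y_j)|\big)\to0 .$$
By (E1)--(E3), the $v_j$ are locally bounded in $C_b^{2,\nu}$, and so
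$H_j(0)$ is bounded. A subsequence converges, with two horizontal
derivatives, to a function $v$ satisfying the hypotheses of
Lemma~\ref{l:liou}. But $E(v;0,1)\ge\frac12$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:smooth}]
All estimates are interior, and we shrink the balls without comment. By
Theorem~\ref{t:local} and (S0), $W$ stays in a fixed compact set
$\mathcal K$ of Hermitian matrices with eigenvalues in $\Gamma$. The function
$$\tilde F(U)=\min_{W'\in\mathcal K}DF(W')(U)$$
is concave and uniformly elliptic on all Hermitian matrices. It equals $F$ on
$\mathcal K$, by concavity and homogeneity.

Write the unitary frame as $\sum_ic_{\al i}(x)X_i$, and put
$\ell_x(A)_{\al\bb}=\sum c_{\al i}\overline{c_{\be j}}A_{ij}$. If $A\ge0$,
then $\ell_x(A)\ge0$, and its trace is comparable to $\tr A$. Moreover
$W=\ell_x(D^2u)+V(x)$, where $V$ is a smooth function of $x$ and the $X_iu$.
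As $\Delta u$ is bounded, (L1) bounds $V$ in $C_b^{0,\nu}$. So
Proposition~\ref{p:ek} applies, after a dilation, to
$$G(x,A)=\tilde F(\ell_x(A)+V(x))-f(x,u(x)),$$
and $u$ is bounded in $C_b^{2,\nu}$.

The rest of the argument uses only that $u$ is an admissible solution of
class $C_b^{2,\nu}$. Since $\de_t$ is a commutator of horizontal fields, $u$
is $C^1$ in the ordinary sense. Left translations commute with the $X_i$. So
the difference quotients of $u$ along a right invariant field $\tilde Y$ are
bounded, and they satisfy linear equations whose coefficients and right sides
are bounded in $C_b^{0,\nu}$. By (L2), $\tilde Yu\in C_b^{2,\nu}$, with a
bound.

Repeating this, we bound $\tilde Y_1\cdots\tilde Y_ju$ in $C_b^{2,\nu}$ for
$j\le m-1$, using the $C^m$ norm of $f$. The right invariant fields span the
tangent space, and locally $C_b^{2,\nu}\subset C^{1,\nu/2}$. This gives the
theorem with $\be=\nu/2$.
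\end{proof}

\section{Proof of Theorem~\ref{t:exist}}\label{s:exist}

\begin{proof}
We use the following comparison repeatedly. If $u$ and $u'$ are admissible,
then at a maximum point of $u-u'$ we have $W(u)\le W(u')$, and so
$F(W(u))\le F(W(u'))$. Note also that a bound for $|\de u|$ bounds the
oscillation of $u$, since $M$ has finite Carnot--Carath\'eodory diameter. Let
$u_*$ be smooth and admissible.

(i) Put $\psi_0=F(W(u_*))e^{su_*}$ and $\psi_t=(1-t)\psi_0+t\mu\psi$.
Consider the equations $F(W)=\psi_te^{-su}$ for $0\le t\le1$. The function
$u_*$ solves the first one. Comparison with $u_*$ gives
\begin{equation}\label{i:c0}
\min(\psi_0/\psi_t)\le e^{-s(u-u_*)}\le\max(\psi_0/\psi_t).
\end{equation}
By Theorem~\ref{t:smooth}, the set of $t$ for which there is a smooth
admissible solution is closed.

The linearization is $\cL+s\psi_te^{-su}$, whose term of order zero is
negative. Join it linearly to $\Delta-1$. The maximum principle, (L2) and
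(L1) show that it is an isomorphism from $C_b^{2,\nu}(M)$ onto
$C_b^{0,\nu}(M)$. The implicit function theorem gives solutions for nearby
$t$, and they are smooth by the end of Section~\ref{s:smooth}. So the set is
also open, and it contains $t=1$. Uniqueness follows by comparison.

(ii) Let $u_s$ be the solution from (i) with $\mu=1$ and $-1\le s<0$. By
(\ref{i:c0}), $e^{-su_s}$ lies between two positive constants independent of
$s$. Theorem~\ref{t:local} bounds the oscillation of $u_s$. Then
Theorem~\ref{t:smooth} bounds $u_s-\min u_s$ in every $C^m$. As $s\to0$, a
subsequence converges to a solution $u_1$ of $F(W)=\mu_1\psi$ with $\mu_1>0$
and $\min u_1=0$. Comparison shows that $\mu_1$ is unique. The difference of
two solutions satisfies a linear equation with no term of order zero, so it
is constant by the strong maximum principle.

(iii) and (iv). Adding a constant to $u$ changes $\mu$, so it suffices to
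solve (\ref{e:s}) for one value of $\mu$. For $0\le t\le1$ and
$v\in C^4(M)$, let $T_t(v)$ be the solution $u$ of
$$F(W(u))=\mu\,\psi\,e^{-tsv},\qquad\min u=0,$$
where $\mu$ is also unknown. For smooth $v$ it exists by (ii). Comparison
with $u_*$ bounds $\mu$ above and below, and Theorems~\ref{t:local} and
\ref{t:smooth} bound $u$ in $C^{4,\be}$, in terms of $\|v\|_{C^4}$. By
approximation, $u$ exists for all $v\in C^4$, and it is unique as in (ii).
Hence $T:[0,1]\times C^4\to C^4$ is continuous and compact, and
$T_0\equiv u_1$.

Let $u$ be a fixed point of $T_t$. Then $u\ge0$, and comparison with $u_1$
gives
\begin{equation}\label{i:mu}
\mu_1\le\mu\le\mu_1e^{\max u}.
\end{equation}
Theorem~\ref{t:local} gives $|\de u|^2\le C(1+\mu)$. So an upper bound for
$\mu$ bounds $\max u$, and then $\|u\|_{C^4}$ by Theorem~\ref{t:smooth}.

For (iii), let $\phi=e^{-nu/2}$ and $p=1+2s/n$. Since $b=-\frac12$,
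Lemma~\ref{l:sym}(a) gives
$$-\Delta\phi=\tfrac n2\,\phi\,(\tr W-\tr B)\ge c\mu\phi^p-C\phi .$$
Integrating against $\theta\wedge(d\theta)^n$ and using H\"older's
inequality, we get $\int\phi^p\le C\mu^{-1-n/(2s)}$. Suppose $\mu\ge1$. By
the gradient estimate, $\phi\ge c$ on a ball of radius $c\mu^{-1/2}$ around a
minimum point of $u$. Hence $\int\phi^p\ge c\mu^{-n-1}$. As $s<\frac12$,
these two inequalities bound $\mu$. All fixed points are therefore bounded in
$C^4$, and $T_1$ has a fixed point by the Leray--Schauder theorem.

For (iv), choose $C_*$ and $R$ so that every fixed point with $\mu\le1$
satisfies $\max u\le C_*$ and $\|u\|_{C^4}\le R$. By Theorem~\ref{t:local},
$C_*$ depends only on the quantities listed in (iv). Put
$\epsilon_0=e^{-C_*-1}$ and
$$\mathcal O=\{v\in C^4(M):\ \max|v|<C_*+1,\ \|v\|_{C^4}<R+1\}.$$
If $\mu_1<\epsilon_0$, then $u_1\in\mathcal O$. By (\ref{i:mu}), a fixed
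point in $\overline{\mathcal O}$ has $\mu\le1$, so it lies in $\mathcal O$.
Hence $I-T_t$ has degree one on $\mathcal O$ for every $t$, and $T_1$ has a
fixed point.

In both cases the fixed point is smooth by Theorem~\ref{t:smooth}.
\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{An} B. Andrews, Pinching estimates and motion of hypersurfaces by
curvature functions, J. Reine Angew. Math. 608 (2007).
\bibitem{BCM} E. Barbosa, L. G. Carneiro and M. Montenegro, The $k$-Yamabe
problem on CR manifolds, arXiv:1205.1840.
\bibitem{BG} F. Baudoin and N. Garofalo, Curvature-dimension inequalities and
Ricci lower bounds for sub-Riemannian manifolds with transverse symmetries,
J. Eur. Math. Soc. 19 (2017).
\bibitem{Bo} J.-M. Bony, Principe du maximum, in\'egalit\'e de Harnack et
unicit\'e du probl\`eme de Cauchy pour les op\'erateurs elliptiques
d\'eg\'en\'er\'es, Ann. Inst. Fourier 19 (1969).
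\bibitem{BB} M. Bramanti and L. Brandolini, Schauder estimates for parabolic
nondivergence operators of H\"ormander type, J. Differential Equations 234
(2007).
\bibitem{CC} L. Caffarelli and X. Cabr\'e, \emph{Fully Nonlinear Elliptic
Equations}, Amer. Math. Soc., 1995.
\bibitem{CY} H.-D. Cao and S.-T. Yau, Gradient estimates, Harnack
inequalities and estimates for heat kernels of the sum of squares of vector
fields, Math. Z. 211 (1992).
\bibitem{CGY} S.-Y. A. Chang, M. Gursky and P. Yang, An a priori estimate for
a fully nonlinear equation on four-manifolds, J. Anal. Math. 87 (2002).
\bibitem{Chen} S.-y. S. Chen, Local estimates for some fully nonlinear
elliptic equations, Int. Math. Res. Not. (2005).
\bibitem{FS1} G. B. Folland and E. M. Stein, Estimates for the
$\bar\de_b$ complex and analysis on the Heisenberg group, Comm. Pure Appl.
Math. 27 (1974).
\bibitem{FS2} G. B. Folland and E. M. Stein, \emph{Hardy Spaces on
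Homogeneous Groups}, Princeton Univ. Press, 1982.
\bibitem{Go} A. Goffi, Interior a priori estimates for supersolutions of
fully nonlinear subelliptic equations under geometric conditions,
arXiv:2305.17122.
\bibitem{GW} P. Guan and G. Wang, Local estimates for a class of fully
nonlinear equations arising from conformal geometry, Int. Math. Res. Not.
(2003).
\bibitem{GV} M. Gursky and J. Viaclovsky, Fully nonlinear equations on
Riemannian manifolds with negative curvature, Indiana Univ. Math. J. 52
(2003).
\bibitem{JL} D. Jerison and J. M. Lee, The Yamabe problem on CR manifolds,
J. Differential Geom. 25 (1987).
\bibitem{Lee} J. M. Lee, Pseudo-Einstein structures on CR manifolds, Amer. J.
Math. 110 (1988).
\bibitem{Li} J. Li, Classification of positive entire solutions of the CR
Yamabe equation on the Heisenberg group, arXiv:2608.10642.
\bibitem{LM} Y. Y. Li and D. D. Monticelli, On fully nonlinear CR invariant
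equations on the Heisenberg group, J. Differential Equations 252 (2012).
\bibitem{LW} Y. Y. Li and B. Wang, Comparison principles for some fully
nonlinear sub-elliptic equations on the Heisenberg group, Anal. Theory Appl.
35 (2019).
\bibitem{Ma} G. A. Margulis, Positive harmonic functions on nilpotent groups,
Soviet Math. Dokl. 7 (1966).
\bibitem{STW} W.-M. Sheng, N. S. Trudinger and X.-J. Wang, The Yamabe problem
for higher order curvatures, J. Differential Geom. 77 (2007).
\bibitem{Si} L. Simon, Schauder estimates by scaling, Calc. Var. Partial
Differential Equations 5 (1997).
\bibitem{Xu} C.-J. Xu, Regularity for quasilinear second-order subelliptic
equations, Comm. Pure Appl. Math. 45 (1992).
\end{thebibliography}

\end{document}
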